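\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate,1]{label={\arabic*.}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\Sel}{Sel}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Heegner cycles in large weight:\\ The odd newforms.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
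The conjectures of Beilinson and Bloch attach a non-trivial algebraic cycle to every newform of root number $-1$.
For any fixed level, we prove that such a cycle exists for all but a bounded number of these forms in each weight.
The Heegner cycle has non-zero $p$-adic Abel--Jacobi image, has infinite order modulo algebraic equivalence, and spans the Bloch--Kato Selmer group.
In level one there are no exceptions.
It follows that the Selmer ranks of the newforms of a given level are as small as their root numbers allow, apart from boundedly many forms in each weight.
We make no assumption on the slope or the residual representation.
The proof is an induction on the primes in the level, carried out on modular symbols over the Iwasawa algebra of $PGL(2,\Z_p)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a newform of even weight $k\ge4$ and trivial character.
If its root number is $-1$, then $L(f,k/2)=0$, and the conjectures of Beilinson, Bloch and Kato \cite{BK} predict a non-trivial, homologically trivial cycle on the motive of $f$, defined over $\Q$.
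The minimalist conjecture predicts in addition that the rank is exactly one for almost all such $f$.
The natural candidate is the Heegner cycle, and the difficulty is to show that it is not zero.

Schoen \cite{Schoen} gave the first examples, in weight four.
For a fixed form, Castella and Hsieh \cite{CH} obtain non-trivial cycles over ring class fields of large conductor, but this says nothing over $\Q$.
Over $\Q$ there have been two general approaches.
Zhang's height formula \cite{Zhang} detects the cycle when $L'(f,k/2)\ne0$, and mollification supplies a positive proportion of such forms in the weight aspect \cite{Liu}; the methods of \cite{ILS} fall short of proportion one even under the Riemann hypothesis.
Howard's classes \cite{Howard} propagate non-vanishing along a Hida family (see \cite{Vigni} for recent conditional results), but the Hida families of a given level contain only boundedly many forms of each weight.
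Selmer classes for root number $-1$ have also been built by deformation arguments \cite{SU}, which do not produce cycles.
For the opposite sign, Jin \cite{Jin} has just shown by a $2$-adic argument that $L(f,k/2)\ne0$ for every eigenform of level one and weight divisible by four.

Our aim is to treat all but boundedly many forms of each weight, at every fixed level.
This is theorem \ref{thm:Main}, and its consequences for Selmer ranks and Griffiths groups are corollaries \ref{cor:Selmer} and \ref{cor:Griff}.
Theorem \ref{thm:LevelOne} removes the exceptions in level one.
We do not prove that $L'(f,k/2)\ne0$ for these forms; that would need the non-degeneracy of the height pairing, which is unknown for $k\ge4$.

The proof plays three quantities against each other:
\begin{enumerate}
\item The $p$-adic logarithms of Heegner cycles.
	These are the values of a single element of the $p$-adic Hecke algebra, so their zeros can be counted, but they depend on $p$.
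\item The heights of Heegner points.
	These are available only in weight two, where they tie the logarithms to complex $L$-values.
\item The central values of forms of root number $+1$ and large weight.
	Their vanishing does not depend on $p$, so they carry information from one prime to the next.
\end{enumerate}
In section \ref{sect:Down} we go from large weight and level $N$ to weight two and level $Np^\infty$.
In section \ref{sect:Up} we return to large weight, now at level $Np^e$.
A congruence modulo $3$ starts the induction.

Several of the ingredients have a history.
The module we use is a form of Emerton's completed homology \cite{Emerton}, and the congruences between modular symbols of different weights go back to Shimura, Hida and Ash--Stevens \cite{AS}.
Lemma \ref{lem:Fu} is a version of the bound by which Fu \cite{Fu} counted Bianchi forms; we include a proof valid for every $p$.
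Congruences between logarithms of Heegner points were developed by Kriz and Li \cite{KrizLi}, and \eqref{eq:Ratio} is an instance of the proportionality found by Gross, Kohnen and Zagier \cite{GKZ}.
The deep results that we quote are gathered in theorem \ref{thm:ext}.

\section{Some notation and conventions}
\label{sect:Notation}

All newforms $f=\sum a_f(m)q^m$ are normalized and have trivial character and even weight $k\ge2$.
We call $f$ even or odd according as its root number $\varepsilon(f)$ is $+1$ or $-1$, and we put $\lambda_f(m)=m^{1-k/2}a_f(m)$.
Let $N\ge1$, let $p\nmid N$ be a prime, and fix an isomorphism $\C\cong\Qb_p$.
Write $\NN=\NN(N,p)$ for the set of newforms of level dividing $Np^e$ for some $e$, and $\NN_k$ for those of weight $k$.

Let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $Np\infty$.
For $f\in\NN$, let $(\rho_f,V_f)$ be the two-dimensional representation of $G_S$ over $\Qb_p$ in which an arithmetic Frobenius at $\ell\nmid Np$ has trace $\lambda_f(\ell)$ and determinant $\ell$.
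It is irreducible.
Its Bloch--Kato Selmer group over a number field $L$ is written $\Sel(L,V_f)$.

An integer $D$ is \emph{admissible} if it is $1$ or an odd fundamental discriminant other than $-3$, and $\chi_D(\ell)=1$ for all primes $\ell\mid Np$.
In that case
\begin{align}
\label{eq:TwistSign}
	\varepsilon(f\otimes\chi_D)=\operatorname{sgn}(D)\,\varepsilon(f), \qquad f\in\NN.
\end{align}
An \emph{admissible pair} consists of coprime admissible integers $D<0<D'$.
It defines a field $K=\Q(\sqrt{DD'})$ and a genus character $\chi$ of the class group of $K$, trivial when $D'=1$.
Choose a prime $\mathfrak{l}$ of $K$ above each $\ell\mid Np$, the one above $p$ being induced by $K\subset\Qb_p$.
Note that $\chi(\mathfrak{l})=1$.
For $M$ composed of primes dividing $Np$, let $\mathfrak{M}$ be the product of powers of these $\mathfrak{l}$ having norm $M$.
Each ideal class $\fa$ gives a Heegner point $x_\fa=(\C/\fa,(\C/\fa)[\mathfrak{M}])$ of $X_0(M)$, and we set
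\[ Z_{D,D'}=\sum_\fa\chi(\fa)(x_\fa-\infty). \]
This divisor is defined over $\Q(\sqrt D,\sqrt{D'})\subset\Q_p$.
A degeneracy map between two such levels translates $\fa$ by a product of the $\mathfrak{l}$, so it carries $Z_{D,D'}$ to $Z_{D,D'}$.

For $k\ge4$, let $Y_k$ be the Kuga--Sato variety of dimension $k-1$ over the modular curve of some full level at least $3$, divisible by $N$ and prime to $p$ \cite{Scholl}.
Take $D'=1$ and $M=N$.
In the fiber $E^{k-2}$ above a point lying over $x_\fa$, form the $(k/2-1)$-fold product of the difference of the graphs of $\pm\sqrt D$.
Applying Scholl's projector and summing over all of these points gives the Heegner cycle \cite{Nekovar}.
It has codimension $k/2$, is homologically trivial, and is defined over $K$.
For a newform $f$ of level $N$ and weight $k$, we write $z_{f,K}\in\Sel(K,V_f)$ for its image under the $p$-adic Abel--Jacobi map.
The auxiliary level affects this class only by a non-zero scalar.
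Complex conjugation acts on it by $-\varepsilon(f)$ \cite[section 6]{Nekovar}.

Let $\X$ be the ordinary locus, cusps included, of the $p$-adic completion of $X_0(N^3)$ over $\Z_p$.
The canonical subgroup embeds its generic fiber in each $X_0(N^3p^e)$, and the points $x_\fa$ lie in the image.
For $f\in\NN_k$, the series
\[ F_f=\sum_{p\nmid m}\frac{\lambda_f(m)}{m}q^m, \qquad F_f^\flat=\sum_{(m,Np)=1}\frac{\lambda_f(m)}{m}q^m \]
are the $q$-expansions of functions on $\X$.
Indeed, the operator $q\frac{d}{dq}$ raises the weight of a $p$-adic modular form by two \cite[chapter V]{Katz}, and one applies its $j$-th power with $j\to\infty$ and $j\to-k/2$ in $\Z_p\times\Z/(p-1)$.
By the $q$-expansion principle, the values of a function on $\X$ are bounded by its largest coefficient.

Finally, let $G=PGL(2,\Z_p)$, with diagonal torus $T$ and principal congruence subgroups $G_n$.
Put $\Lambda=\Z_p[[G]]$ and $\Lambda_n=\Z_p[[G_n]]$.
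These rings are Noetherian, and for $n\ge2$ the group $G_n$ is uniform and $\Lambda_n$ is a domain.
A finitely generated $\Lambda$-module is \emph{torsion} if it has rank zero over $\Lambda_2$, or equivalently over every $\Lambda_n$, $n\ge2$.
Implied constants may depend on $N$, $p$, $e$ and $D$, but never on $k$ or $n$.

\section{The main results}

We begin with the results taken from the literature.

\begin{thm}
\label{thm:ext}\
\begin{enumerate}
\item Let $f\in\NN_2$ have level $M$.
	There is $c_f>0$ such that, for every admissible pair, the $f$-component of $Z_{D,D'}$ in $J_0(M)(\Qb)\otimes\R$ has absolute N\'eron--Tate height
	\[ c_f\,|DD'|^{1/2}\,\frac{d}{ds}\Big|_{s=1}L(f\otimes\chi_D,s)L(f\otimes\chi_{D'},s). \]
\item If a newform $f$ of weight two has analytic rank $r\le1$, then its abelian variety $A_f$ has rank $r\dim A_f$ over $\Q$.
	If a newform $f$ of any weight has $L(f,k/2)\ne0$, then $\Sel(\Q,V_f)=0$.
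\item Let $f$ be an even newform, and fix a finite set of primes containing those of its level.
	There are fundamental discriminants $D<0<D'$, with all of these primes split in both fields, such that $L'(f\otimes\chi_D,k/2)\ne0$ and $L(f\otimes\chi_{D'},k/2)\ne0$.
\item Let $p$ be odd, let $f$ have level $N$ and weight $k\ge4$, and let $K=\Q(\sqrt D)$ with $D<0$ admissible.
	Then $\sum_\fa F_f(x_\fa)$ is a non-zero multiple of the Bloch--Kato logarithm of $z_{f,K}$ at the chosen prime above $p$.
	In particular, the sum vanishes if $z_{f,K}=0$.
\item If $f$ has weight two and $P\in A_f(\Qb)$ has infinite order, then the $p$-adic logarithm $\log_f(P)$ attached to the differential $f\frac{dq}{q}$ is not zero.
\item If $Q$ is a finitely generated $\Lambda_2$-module of rank $r$, then
	\[ \dim\Q_p\otimes_{\Lambda_n}Q=r\,[G_2:G_n]+O(p^{2n}). \]
	Moreover, the ring $\Lambda$ is prime.
\end{enumerate}
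\end{thm}

Part 1 is \cite[theorem I.6.3]{GZ}.
Part 2 is due to Gross--Zagier and Kolyvagin--Logachev \cite{KL} and to Kato \cite[theorem 14.2]{Kato}.
Part 3 is the main theorem of \cite{BFH}.
Part 4 is the formula of Bertolini, Darmon and Prasanna \cite[section 3 and theorem 5.13]{BDP}, rewritten for classical Heegner cycles in \cite[section 4.1]{BDP2}.
Part 5 is proved in \cite{BSW}.
It follows from the $p$-adic analytic subgroup theorem \cite[theorem 2.2]{FP}: otherwise $A_f$ would have a proper, non-zero abelian subvariety stable under a totally real field of degree $\dim A_f$, which is impossible.
The estimate in part 6 is Harris's \cite{Harris}, see also \cite{BLLS}.
Since $G$ has no non-trivial finite normal subgroup, $\Lambda/p$ is prime by \cite[theorem A]{AB}, and so is $\Lambda$, being $p$-torsion-free and $p$-adically separated.

\subsection{The Heegner cycles}

\begin{thm}
\label{thm:Main}
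	Let $p\nmid N$ be an odd prime, and let $K$ be an imaginary quadratic field of odd discriminant $D\ne-3$ in which every prime dividing $Np$ splits.
	There is a constant $C=C(N,p,K)$ such that, for every even $k\ge4$, all but at most $C$ of the newforms $f$ of level $N$ and weight $k$ satisfy
	\[ z_{f,K}\ne0, \qquad \Sel(K,V_f)=\Qb_p\,z_{f,K}. \]
\end{thm}

The number of newforms of level $N$ grows linearly in $k$, so the exceptional proportion is $O(1/k)$.
We do not make $C$ explicit, except in one case.

\begin{thm}
\label{thm:LevelOne}
	Let $p=3$ and $K=\Q(\sqrt{-11})$.
	Then $z_{f,K}\ne0$ for every cuspidal eigenform $f$ of level one.
	If $k\equiv2\pmod4$, then $z_{f,K}$ spans $\Sel(\Q,V_f)$.
\end{thm}

\subsection{The ranks over $\Q$}
Let $n_k^-(N)$ be the number of odd newforms of level $N$ and weight $k\ge4$.

\begin{cor}
\label{cor:Selmer}
	Let $p\nmid 2N$.
	For all but $O(1)$ of the newforms $f$ of level $N$ and weight $k$, the group $\Sel(\Q,V_f)$ is spanned by algebraic cycles and has dimension $\frac{1-\varepsilon(f)}{2}$.
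	The sum of the dimensions over all of these newforms is $n_k^-(N)+O(1)$.
\end{cor}

\begin{cor}
\label{cor:Griff}
	The homologically trivial cycles of codimension $k/2$ on $Y_k$ which are defined over $\Q$ have rank at least $n_k^-(N)-O(1)$ modulo algebraic equivalence.
	For $N=1$, $p=3$ and $k\equiv2\pmod4$, the rank is at least $\dim S_k(SL(2,\Z))$.
\end{cor}

From now on $p$ may be any prime not dividing $N$, including $2$.

\section{Background}

\subsection{The modular symbols}
\label{sect:Symbols}
Let $\Gamma\subset GL(2,\Z)$ consist of the matrices with lower left entry divisible by $N$.
Let $\mathcal{D}$ be the group of divisors of degree zero on $\mathbb{P}^1(\Q)$, and write $\{a,b\}=(b)-(a)$.
By \cite{Manin}, the left $\Lambda$-module
\[ \M=\M_N=\Lambda\otimes_{\Z[\Gamma]}\mathcal{D} \]
is finitely generated.
A double coset $\Gamma\alpha\Gamma=\bigsqcup\Gamma\alpha_i$ with $\alpha\in GL(2,\Z_{(p)})$ acts $\Lambda$-linearly by
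\[ \lambda\otimes\delta\mapsto\sum_i\lambda\alpha_i^{-1}\otimes\alpha_i\delta. \]
This defines the operators $T_\ell$ for $\ell\nmid Np$ and the Fricke involution $w_N$, and the same formula gives degeneracy operators $\M_{N'}\to\M_N$ for $N'\mid N$.
Let $\TT$ be the closed $\Z_p$-subalgebra of $\operatorname{End}_\Lambda(\M)$ generated by the $T_\ell$.
It is compact and commutative.

Let $P_k$ be the space of polynomials over $\Q_p$ of degree at most $k-2$, with the right action of $G$ given by
\begin{align}
\label{eq:Action}
	(P|g)(z)=g'(z)^{1-k/2}P(gz).
\end{align}
For an open subgroup $H\subset G$, put
\[ \M(k,H)=\bigl(P_k\otimes\Qb_p[H\backslash G]\bigr)\otimes_\Lambda\M. \]
This is a classical space of modular symbols of weight $k$ \cite{Merel}, with a single sign because $\Gamma$ contains matrices of determinant $-1$.
It is the direct sum of an Eisenstein part, of dimension at most the number of cusps, and the kernel of the boundary map.
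The latter, the cuspidal part, is a direct sum of $f$-parts with $f\in\NN_k$, on which $T_\ell$ acts by $\lambda_f(\ell)$.
We need three cases.
\begin{enumerate}[label=(\alph*)]
\item $H$ is the group of matrices which are upper triangular modulo $p^e$.
	Integration makes the cuspidal part dual to $S_k(\Gamma_0(Np^e))$.
\item $k=2$ and $H=TG_n$.
	After the substitution $z\mapsto z/p^n$, the cuspidal part is dual to $S_2(\Gamma_0(Np^{2n}))$.
\item $k=2$ and $H=G_n$.
	There are $O(p^{2n})$ cusps, and the $f$-part has dimension $\asymp\dim\pi_{f,p}^{G_n}$, where $\pi_{f,p}$ is the local representation attached to $f$ at $p$.
\end{enumerate}
Every $f\in\NN$ occurs in case (a), so it defines a continuous character $t\mapsto t(f)$ of $\TT$.
The recursion
\[ \lambda_f(\ell^{j+1})=\lambda_f(\ell)\lambda_f(\ell^j)-\ell\lambda_f(\ell^{j-1}) \]
does not involve the weight.
Hence for $(m,Np)=1$ there is $T_m\in\TT$ with $T_m(f)=\lambda_f(m)$ for all $f\in\NN$.

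\subsection{The winding elements}
For admissible $D'>0$, set
\[ m_{D'}=\sum_{a\bmod D'}\chi_{D'}(a)\,u_a^{-1}\otimes u_a\{0,\infty\}\in\M, \qquad u_a=\begin{pmatrix}1&a/D'\\0&1\end{pmatrix}. \]
Each term depends only on $a$ modulo $D'$.
In cases (a) and (b), the vector $v=z^{k/2-1}\otimes H$ is fixed by $T$.
Choose the representatives $a$ divisible by $p^n$ in case (b), so that $u_a\in H$ in both cases.
Since $\chi_{D'}$ is even and is trivial on the primes dividing $Np$, the Gauss sum and the Mellin transform give
\begin{align}
\label{eq:Period}
	\langle f(dz),v\otimes m_{D'}\rangle=c_k\,d^{-k/2}\sqrt{D'}\,L(f\otimes\chi_{D'},k/2)
\end{align}
for every form $f(dz)$ of the level in question, where $c_k\ne0$ depends only on $k$.

Fix a prime $\ell\nmid Np$ and put $\eta=T_\ell-\ell-1$.
Deligne's bound gives $\eta(f)\ne0$ for all $f\in\NN$.
In case (b), the endpoints of $v\otimes m_{D'}$ are equivalent to $0$ or $\infty$, and $\eta$ kills both cusps.
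Thus $v\otimes\eta m_{D'}$ is cuspidal in case (b).

\subsection{The change of weight}
\begin{lem}
\label{lem:Transfer}
	Let $Q$ be $\M$ or $\Lambda$.
	Suppose that $x\in Q$ satisfies $TG_n\otimes x=0$ in $\Q_p[TG_n\backslash G]\otimes_\Lambda Q$ for every $n$.
	Then $v\otimes x=0$ in $W\otimes_\Lambda Q$ for every finite-dimensional continuous right representation $W$ of $G$ over $\Q_p$ and every $T$-fixed $v\in W$.
\end{lem}
\begin{proof}
The torsion of $\Z_p[TG_n\backslash G]\otimes_\Lambda Q$ is killed by $12$.
For $Q=\Lambda$ there is none.
For $Q=\M$, Manin's presentation \cite{Manin} shows that the torsion in the coinvariants of $\mathcal{D}$ under a finite-index subgroup of $SL(2,\Z)$ is killed by $6$, and the matrices of determinant $-1$ cost a further factor $2$.

Choose a $G$-stable lattice $W^\circ$ containing $v$.
Given $j$, the class of $v$ in $W^\circ/p^j$ is fixed by $TG_n$ for large $n$.
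Therefore $12\,v\otimes x\in p^j(W^\circ\otimes_\Lambda Q)$ for every $j$.
This module is finitely generated over $\Z_p$, so $12\,v\otimes x=0$.
\end{proof}

\section{The action of $\Lambda$ on polynomials}

\subsection{The elements of $\Lambda$ as differential operators}
\begin{lem}
\label{lem:Fu}
	Let $s\ge2$, and let $Q$ be a finitely generated $\Lambda_s$-module of rank zero.
	Then $\dim P_k\otimes_{\Lambda_s}Q$ is bounded independently of $k$.
\end{lem}
\begin{proof}
The module $Q$ is a quotient of a finite sum of modules $\Lambda_s/\Lambda_s\delta$ with $\delta\ne0$.
So it suffices to bound the kernel of such a $\delta$ on $P_k$.

Regard $\delta$ as a measure, and write $\norm{\cdot}$ for the Gauss norm.
For $g\in G_s$, both $gz-z$ and $g'(z)-1$ lie in $p^2\Z_p\langle z\rangle$.
Taylor's formula in \eqref{eq:Action} gives, with $r=k/2-1$,
\[ P|\delta=\sum_{j\ge0}a_j(r,z)P^{(j)}(z), \qquad a_j(r,z)=\int_{G_s}g'(z)^{-r}\frac{(gz-z)^j}{j!}\,d\delta(g). \]
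Here $a_j\in\Z_p\langle r,z\rangle$ and $\norm{a_j}\le p^{-j}$.
The matrix coefficients of the $P_k$ span the regular functions on $PGL(2)$, which are dense in the continuous functions on $G_s$.
Hence the $a_j$ are not all zero.

The coefficients of the powers of $z$ in all of the $a_j$ generate an ideal $(b)$ of the principal ideal domain $\Q_p\langle r\rangle$.
Discard the finitely many $k$ with $b(r)=0$, and divide every $a_j$ by $b$.
We still have $\norm{a_j}\to0$, and now finitely many of the coefficients generate the unit ideal.
Thus
\[ A(r)=\max_j\norm{a_j(r,\cdot)} \]
has a positive lower bound on $\Z_p$.
It follows that the largest index $d=d(r)$ attaining this maximum is bounded.
We claim that the kernel has dimension at most $d$.

Suppose that it contains linearly independent polynomials $R_0,\ldots,R_d$.
Their Wronskian is not zero, so there are $c_\nu\in\Q_p(z)$ for which $y_i=\sum_\nu c_\nu R_\nu^{(i)}$ vanishes when $i<d$ but not when $i=d$.
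Let $i_0\ge d$ be the least index at which $\norm{y_i}$ is maximal, and put $m=i_0-d$.
Differentiating the equations $R_\nu|\delta=0$ a total of $m$ times and combining them, we find
\[ \sum_ib_iy_i=0, \qquad b_i=\sum_{l=0}^m\binom ml\partial_z^l\,a_{i-m+l}(r,z), \]
where $a_j=0$ for $j<0$.
Differentiation does not increase the norm.
So $\norm{b_i}\le A(r)$ for all $i$, with equality at $i=i_0$ and strict inequality for $i>i_0$.
The term $b_{i_0}y_{i_0}$ is then strictly larger than all of the others, a contradiction.
\end{proof}

\begin{lem}
\label{lem:Rank}
	If $\delta\in\Lambda$ is not zero, then its rank on $P_k$ tends to infinity with $k$.
\end{lem}
\begin{proof}
The ring $\Lambda$ is prime and Noetherian, so by Goldie's theorem the ideal $\Lambda\delta\Lambda$ contains a non-zero-divisor $c=\sum_{i=1}^s\alpha_i\delta\beta_i$.
Since $\Lambda c\cong\Lambda$, the module $\Lambda/\Lambda c$ is torsion.
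By lemma \ref{lem:Fu}, $c$ has rank $k-O(1)$ on $P_k$, and so $\delta$ has rank at least $k/s-O(1)$.
\end{proof}

\subsection{The zeros of an ideal}
For an ideal $\fb\subset\TT$, let $\mathcal{Z}(\fb)$ be the set of $f\in\NN$ with $t(f)=0$ for all $t\in\fb$.
Call $\fb$ \emph{large} if $\M/\fb\M$ is torsion.
Call a set $\mathcal{E}\subset\NN_2$ \emph{thin} if
\[ \sum_{f\in\mathcal{E}}\dim\pi_{f,p}^{G_n}=o(p^{3n}). \]

\begin{prop}
\label{prop:Large}
	An ideal $\fb$ is large if and only if $\mathcal{Z}(\fb)\cap\NN_2$ is thin.
	In that case, for each $e\ge0$, the set $\mathcal{Z}(\fb)$ contains $O(1)$ forms of weight $k$ and level dividing $Np^e$.
\end{prop}
\begin{proof}
The quotient $\M(k,H)/\fb\M(k,H)$ is the sum of the $f$-parts with $f\in\mathcal{Z}(\fb)$ and a quotient of the Eisenstein part.
It is also $P_k\otimes_{\Z_p[[H]]}(\M/\fb\M)$, with scalars extended to $\Qb_p$.
The first claim now follows from case (c) and part 6 of theorem \ref{thm:ext}.
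The second follows from case (a) and lemma \ref{lem:Fu} with $s=\max(e,2)$.
\end{proof}

\section{The Heegner elements of the Hecke algebra}

\subsection{In all weights}
\begin{lem}
\label{lem:Interp}
	For each admissible pair there is $t_{D,D'}\in\TT$ such that, for all $f\in\NN$,
	\begin{align}
	\label{eq:Interp}
		t_{D,D'}(f)=\sum_\fa\chi(\fa)F_f^\flat(x_\fa)=\prod_{\ell\mid N}L_\ell(f,k/2)^{-1}\sum_\fa\chi(\fa)F_f(x_\fa).
	\end{align}
\end{lem}
\begin{proof}
We have $F_f^\flat(q)=\sum_d c_d\,d^{-k/2}F_f(q^d)$, where $\sum_d c_d\,d^{-s}=\prod_{\ell\mid N}L_\ell(f,s)^{-1}$.
The second equality follows, because the degeneracy maps preserve $\sum\chi(\fa)x_\fa$.

Since $\TT$ is compact, it suffices to satisfy the first equality on a finite set of forms, which we may take stable under the Galois group of $\Q_p$.
Let $U$ be the space of linear combinations of the corresponding $F_f^\flat$ whose $q$-expansions have coefficients in $\Q_p$.
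The functional $F\mapsto\sum\chi(\fa)F(x_\fa)$ takes values in $\Q_p$ on $U$, as the divisor is defined over $\Q_p$.
It is integral on the lattice of integral $q$-expansions.
The dual of that lattice is spanned by the coefficient functionals $a_m$ with $(m,Np)=1$, so our functional is a finite sum $\sum\gamma_ma_m$ with $\gamma_m\in\Z_p$.
We may take $\sum\gamma_mT_m/m$.
\end{proof}

Let $\fh=\fh(N,p)$ be the ideal generated by the $t_{D,1}$ for all admissible $D<0$.

\subsection{In weight two}
\begin{prop}
\label{prop:WeightTwo}
	Let $f\in\NN_2$, and let $(D,D')$ be an admissible pair.
	Then $t_{D,1}(f)\ne0$ if and only if $L(f,s)L(f\otimes\chi_D,s)$ has a simple zero at $s=1$.
	Furthermore,
	\begin{align}
	\label{eq:Ratio}
		t_{D,D'}(f)^2\,L(f,1)=t_{D,1}(f)^2\sqrt{D'}\,L(f\otimes\chi_{D'},1).
	\end{align}
\end{prop}
\begin{proof}
We first identify $t_{D,D'}(f)$ with a logarithm; compare \cite[section 2]{KrizLi}.
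The form $f^\flat=\sum_{(m,Np)=1}a_f(m)q^m$ has level $N^3p^e$ for some $e\ge1$.
For a point $x$ of $\X$, put $I(x)=\log_{f^\flat}(x-\infty)$.
An abelian integral is analytic on every open disc \cite[section 3]{KRZB}, and $I$ and $F_f^\flat$ have the same differential.
So $I-F_f^\flat$ is constant on each residue disc of $\X$.

Let $x$ have good reduction, and let $y_1,\ldots,y_p$ be its quotients by the non-canonical subgroups of order $p$.
These points lie in a single residue disc, and every disc of good reduction arises in this way.
The operator $U_p$ kills $f^\flat$ and $F_f^\flat$, and it sends $\infty$ to $p\cdot\infty$.
Hence $\sum_iI(y_i)=\sum_iF_f^\flat(y_i)=0$, and the constant is zero.
Writing $f^\flat$ in terms of the $f(dz)$, we conclude that
\[ t_{D,D'}(f)=\log_{f^\flat}(Z_{D,D'})=\prod_{\ell\mid Np}L_\ell(f,1)^{-1}\cdot\log_f(Z_{D,D'}). \]
The Euler factor is not zero, so the first claim follows from parts 1 and 5 of theorem \ref{thm:ext}.

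If $f$ is odd, both sides of \eqref{eq:Ratio} vanish by \eqref{eq:TwistSign}.
Suppose that $f$ is even, of level $M$, with coefficient field $E\subset\R$.
Let $Z(D')$ be the $f$-component of $Z_{D,D'}$ in $J_0(M)(\Qb)\otimes E$.
Its height is
\[ c_f\,|DD'|^{1/2}L'(f\otimes\chi_D,1)L(f\otimes\chi_{D'},1). \]
If $L'(f\otimes\chi_D,1)=0$, then every $Z(D')$ vanishes and we are done.
Otherwise, by part 2 of theorem \ref{thm:ext}, the subspace of the $f$-component on which the Galois group acts by $\chi_D$ is a line $E\cdot P$.
A priori $Z(D')$ lies in the sum of the eigenspaces for $\chi_D$ and $\chi_{D'}$.
But either $L(f\otimes\chi_{D'},1)=0$ and $Z(D')=0$, or the second eigenspace is zero, again by part 2.
Thus $Z(D')=c(D')P$ with $c(D')\in E$.
Comparing heights, $c(D')^2$ equals $\sqrt{D'}L(f\otimes\chi_{D'},1)$ times a factor independent of $D'$.
The same is then true of $t_{D,D'}(f)^2$, and this is \eqref{eq:Ratio}.
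\end{proof}

\subsection{The base case}
\begin{lem}
\label{lem:Base}
	Let $N=1$ and $p=3$.
	Then $t_{-11,1}(f)$ is a $3$-adic unit for every $f\in\NN$.
\end{lem}
\begin{proof}
By a theorem of Serre \cite[p.~710]{Serre}, an odd two-dimensional representation over $\overline{\F}_3$ which is unramified outside $3$ is reducible.
The only characters available are $1$ and the cyclotomic character $\omega$.
So the reduction of $V_f$ has constituents $1$ and $\omega$, and $\lambda_f(m)\equiv\sigma(m)$ for $3\nmid m$, modulo the maximal ideal.
Ramanujan's congruence $\tau(m)\equiv m\sigma(m)\pmod3$ and the congruence $E_4\equiv1\pmod 3$ give
\[ F_f^\flat\equiv\sum_{m\ge1}m\sigma(m)q^m\equiv\Delta\equiv1/j. \]
The only supersingular invariant in characteristic $3$ is $0$, so $1/j$ is a function on $\X$, and the congruence holds at every point.
The field $\Q(\sqrt{-11})$ has class number one, $3$ splits in it, and its singular modulus $-2^{15}$ is a $3$-adic unit.
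\end{proof}

\section{Going Down in Weight}
\label{sect:Down}

The hypothesis carried through the induction is the following.
\begin{quote}
	$E(N)$: The number of even newforms of weight $k$ and level dividing $N$ with $L(f,k/2)=0$ is bounded independently of $k$.
\end{quote}
Let $\NN_2^*$ be the set of $f\in\NN_2$ with $L(f,1)\ne0$.

\begin{prop}
\label{prop:Down}
	Assume $E(N)$.
	If $\fb\subset\TT$ is an ideal and $\mathcal{Z}(\fb)$ does not meet $\NN_2^*$, then $\fb$ is large.
\end{prop}
\begin{proof}
Call a $\Lambda$-linear map $\phi:\M_N\to\Lambda$ \emph{degenerate} if, for every $n$, the induced map on $\M(2,TG_n)$ kills the $f$-part for each $f\in\NN_2^*$.
If $\M/\fb\M$ is not torsion, it has a non-zero $\Lambda_2$-linear map $\psi$ to the Noetherian domain $\Lambda_2$.
Then
\[ \phi(x)=\sum_{g\in G/G_2}g\,\psi(g^{-1}x) \]
is non-zero and $\Lambda$-linear, and it is degenerate because it kills $\fb\M$.
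So it suffices to show that every degenerate $\phi$ is zero.

We use induction on the divisors of $N$, all of which satisfy hypothesis $E$.
The degeneracy operators and $w_N$ send $f$-parts to $f$-parts.
Hence $\phi$ kills the images of $\M_{N'}$ for every proper divisor $N'$ of $N$.
Also $\phi\pm\phi\circ w_N$ is degenerate, so we may assume $\phi\circ w_N=\epsilon\phi$ with $\epsilon=\pm1$.

Let $t\in\TT$ and $x=t\eta m_1$.
The image of $x$ in $\M(2,TG_n)$ is cuspidal, and by \eqref{eq:Period} its $f$-component vanishes unless $f\in\NN_2^*$.
It is therefore killed by $\phi$.
Applying lemma \ref{lem:Transfer} to $\phi(x)\in\Lambda$, we see that the induced map
\[ \phi_k:\M(k,G)\to P_k\otimes\Qb_p \]
kills $z^{k/2-1}\otimes t\eta m_1$ for every $k$ and every $t$.

Now take $k$ with $(-1)^{k/2}=\epsilon$, and consider the $f$-part of $\M(k,G)$.
If the level of $f$ is less than $N$, this part is spanned by images of degeneracy operators, so $\phi_k$ kills it.
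If the level is $N$, it is a line on which $w_N$ acts by $(-1)^{k/2}\varepsilon(f)$, so $\phi_k$ kills it when $f$ is odd.
If the level is $N$ and $L(f,k/2)\ne0$, then $z^{k/2-1}\otimes\eta m_1$ has a non-zero component on this line by \eqref{eq:Period}.
The line then lies in the span of the Hecke translates of that vector, and again $\phi_k$ kills it.

What remains is the Eisenstein part and the lines of the even forms with $L(f,k/2)=0$.
By $E(N)$, the rank of $\phi_k$ is bounded for these $k$.
But its image contains $P_k|\delta$ for every $\delta\in\phi(\M)$, so $\phi=0$ by lemma \ref{lem:Rank}.
\end{proof}

\section{Going Up in Level}
\label{sect:Up}

\begin{prop}
\label{prop:Up}
	If $\fh(N,p)$ is large, then $E(Np^e)$ holds for every $e\ge0$.
\end{prop}
\begin{proof}
For an admissible pair, consider
\[ x=\eta\bigl(t_{D,D'}^2\,m_1-t_{D,1}^2\,m_{D'}\bigr)\in\M. \]
Its image in $\M(2,TG_n)$ is cuspidal, and it pairs to zero with every $f(dz)$ by \eqref{eq:Period} and \eqref{eq:Ratio}.
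So this image is zero for all $n$.
By lemma \ref{lem:Transfer}, $v\otimes x=0$ in case (a) as well.
Pairing with a newform, we obtain
\begin{align}
\label{eq:RatioK}
	t_{D,D'}(f)^2\,L(f,k/2)=t_{D,1}(f)^2\sqrt{D'}\,L(f\otimes\chi_{D'},k/2)
\end{align}
for every $f\in\NN$, whatever its weight.

Let $f$ be even and outside $\mathcal{Z}(\fh)$, and choose $D$ with $t_{D,1}(f)\ne0$.
Part 3 of theorem \ref{thm:ext}, applied to the primes dividing $2NpD$, gives an admissible pair $(D,D')$ with $L(f\otimes\chi_{D'},k/2)\ne0$.
Then \eqref{eq:RatioK} forces $L(f,k/2)\ne0$.
Proposition \ref{prop:Large} bounds the number of remaining forms.
\end{proof}

\begin{cor}
\label{cor:Induction}
	The statement $E(N)$ holds for every $N$, and $\fh(N,p)$ is large for every $p\nmid N$.
\end{cor}
\begin{proof}
By lemma \ref{lem:Base}, the ideal $\fh(1,3)$ has no zeros, so it is large by proposition \ref{prop:Large}.
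Proposition \ref{prop:Up} then gives $E(1)$, which also follows from \cite{Jin}.

Assume $E(N)$, and let $p\nmid N$.
For $f\in\NN_2^*$, part 3 of theorem \ref{thm:ext}, applied to the primes dividing $6Np$, gives an admissible $D<0$ with $L'(f\otimes\chi_D,1)\ne0$.
Then $t_{D,1}(f)\ne0$ by proposition \ref{prop:WeightTwo}.
So $\fh(N,p)$ is large by proposition \ref{prop:Down}, and $E(Np^e)$ follows from proposition \ref{prop:Up}.
Induction on the number of prime factors completes the proof.
\end{proof}

A single Heegner element already suffices:

\begin{cor}
\label{cor:OneField}
	For every admissible $D<0$, the ideal generated by $t_{D,1}$ is large.
\end{cor}
\begin{proof}
Let $f\in\NN_2$ satisfy $t_{D,1}(f)=0$.
By proposition \ref{prop:WeightTwo} and \eqref{eq:TwistSign}, one of $f$ and $f\otimes\chi_D$ has analytic rank at least two.
By the same proposition, either $f\in\mathcal{Z}(\fh(N,p))$ or $f\otimes\chi_D\in\mathcal{Z}(\fh(ND^2,p))$.
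The forms of weight two in each of these zero sets make up a thin set, by corollary \ref{cor:Induction} and proposition \ref{prop:Large}.
Twisting by $\chi_D$ is injective and does not change $\pi_{f,p}$.
So our $f$ lie in a thin set, and proposition \ref{prop:Large} applies.
\end{proof}

\section{The structure of the Selmer groups}

\subsection{The upper bound}
Nekov\'a\v{r} \cite{Nekovar} bounds the Selmer group by the Euler system of Heegner cycles.
Since our $p$ is fixed while $k$ grows, we argue by semicontinuity instead, which imposes no condition on $p$.

\begin{prop}
\label{prop:H1}
	The dimension of $H^1(G_S,V_f)$ is bounded for $f\in\NN$.
	It is at most one for all but $O(1)$ of the newforms of weight $k$ and level dividing $N$.
\end{prop}
\begin{proof}
As $G_2$ is a pro-$p$ group, every residual system of eigenvalues coming from $\NN$ occurs in the finite module $\F_p\otimes_{\Lambda_2}\M$.
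So some open normal subgroup $H\subset G_S$ acts trivially on the semisimplified reduction of every $V_f$.
Let $\GG$ be the quotient of $G_S$ by the kernel of the map from $H$ to its maximal pro-$p$ quotient.
Every $\rho_f$, and every continuous cocycle with values in $V_f$, factors through $\GG$.
By class field theory, $\GG$ has finitely many topological generators $g_1,\ldots,g_d$, and we take $d\ge2$.

A cocycle is the same as a homomorphism from the augmentation ideal of $\Z_p[[\GG]]$ to $V_f$, and this ideal is generated by the $g_i-1$.
The space of cocycles is therefore
\[ \Bigl\{(v_i)\in V_f^d\Bigm|\sum\rho_f(a_i)v_i=0\text{ whenever }\sum a_i(g_i-1)=0\text{ in }\Z_p[[\GG]]\Bigr\}. \]
Its dimension is $2+\dim H^1(G_S,V_f)$ and is at most $2d$, which proves the first claim.

Let $\fb$ be the ideal of all $t\in\TT$ vanishing at every $f\in\NN$ with $\dim H^1(G_S,V_f)\ge2$.
By corollary \ref{cor:Induction} and propositions \ref{prop:Down} and \ref{prop:Large}, it suffices to show that no $f_0\in\NN_2^*$ lies in $\mathcal{Z}(\fb)$.

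For such a form, $\Sel(\Q,V_{f_0})=0$.
Local duality for $A_{f_0}$ shows that $H^1(\Q_\ell,V_{f_0})=0$ for $\ell\ne p$, and that the local Selmer condition at $p$ has codimension one.
Hence $\dim H^1(G_S,V_{f_0})\le1$.
So finitely many of the relations $(a_i)$ form a matrix $A$ over $\Z_p[[\GG]]$ for which $\rho_{f_0}(A)$ has rank at least $s=2d-3$.

Write $e_s$ for the $s$-th elementary symmetric function of the eigenvalues of a matrix.
By Burnside's theorem, there is a matrix $B$ over $\Qb_p[\GG]$ such that $\rho_{f_0}(BA)$ is an idempotent of rank $s$, and so $e_s(\rho_{f_0}(BA))\ne0$.
This last condition is the non-vanishing of a polynomial in the coefficients of $B$, so it can be met with $B$ over $\Z[\GG]$.
By Newton's identities, $s!\,e_s(\rho_f(BA))$ is an integral polynomial in traces $\operatorname{tr}\rho_f(a)$ with $a\in\Z_p[[\GG]]$.
By Chebotarev's theorem and the compactness of $\TT$, each such trace is given, for all $f\in\NN$ at once, by an element of $\TT$.
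We obtain $t\in\TT$ with
\[ t(f)=s!\,e_s(\rho_f(BA)), \qquad f\in\NN. \]
If $t(f)\ne0$, then $\rho_f(A)$ has rank at least $s$, and $\dim H^1(G_S,V_f)\le1$.
Thus $t\in\fb$, while $t(f_0)\ne0$.
\end{proof}

\subsection{The proofs of the main results}

\begin{proof}[Proof of theorem \ref{thm:Main}]
By corollary \ref{cor:OneField} and proposition \ref{prop:Large}, we have $t_{D,1}(f)\ne0$ for all but $O(1)$ of the forms.
For these, \eqref{eq:Interp} and part 4 of theorem \ref{thm:ext} give $z_{f,K}\ne0$.

Next,
\[ \Sel(K,V_f)=\Sel(\Q,V_f)\oplus\Sel(\Q,V_{f\otimes\chi_D}). \]
Both newforms have level dividing $ND^2$, and exactly one of them is even.
With $O(1)$ exceptions, the even one has non-zero central value by $E(ND^2)$, so its Selmer group vanishes by part 2 of theorem \ref{thm:ext}.
With $O(1)$ exceptions, the Selmer group of the odd one has dimension at most one, by proposition \ref{prop:H1} at level $ND^2$.
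\end{proof}

\begin{proof}[Proof of theorem \ref{thm:LevelOne}]
The non-vanishing follows from lemma \ref{lem:Base} and part 4 of theorem \ref{thm:ext}.
If $k\equiv2\pmod4$, then $f$ is odd, so $z_{f,K}$ is fixed by complex conjugation and lies in $\Sel(\Q,V_f)$.

The groups $H^1(G_S,\F_3)$ and $H^1(G_S,\mu_3)$ are one-dimensional; they come from the cubic subfield of $\Q(\zeta_9)$ and from the class of $3$.
The global Euler characteristic formula then gives $H^2(G_S,\F_3)=H^2(G_S,\mu_3)=0$.
These modules are the residual constituents of $V_f$, so $H^2(G_S,V_f)=0$.
The same formula now gives $\dim H^1(G_S,V_f)=1$.
\end{proof}

\begin{proof}[Proof of corollaries \ref{cor:Selmer} and \ref{cor:Griff}]
Choose any $K$ as in theorem \ref{thm:Main}, and let $Z$ be the sum of the Heegner cycle and its complex conjugate.
Complex conjugation acts on $z_{f,K}$ by $-\varepsilon(f)$.
So for a non-exceptional $f$, the group $\Sel(\Q,V_f)$ is zero if $f$ is even, and is spanned by the non-zero class of $Z$ if $f$ is odd.
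The exceptional forms contribute $O(1)$ to the sum of the dimensions, by the first claim of proposition \ref{prop:H1}.

If a cycle is algebraically equivalent to zero, then over some finite extension of $\Q$ its Abel--Jacobi class in $V_f$ is induced by a Galois-equivariant map from the Tate module of a Jacobian to $V_f$.
The Hodge--Tate weights are $0,1$ on one side and $1-k/2,k/2$ on the other, so this map is zero.
Restriction to a finite extension is injective on $H^1$ with these coefficients, so the Abel--Jacobi maps factor through algebraic equivalence.
The Hecke operators separate the newforms, so the images of the Hecke translates of $Z$ span $\bigoplus\Qb_p\,z_{f,K}$, the sum being over the odd $f$.
Theorems \ref{thm:Main} and \ref{thm:LevelOne} give the stated bounds for the dimension of this space.
\end{proof}

\end{document}
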